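\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\makeatletter
\renewcommand\subsubsection{\@startsection{subsubsection}{3}{\z@}%
{.5\linespacing\@plus.7\linespacing}{-.5em}{\normalfont\bfseries}}
\makeatother

\title[Signed solutions to Fokker--Planck equations]{Uniqueness of signed solutions to Fokker--Planck equations and strong uniqueness of Dirichlet operators}
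\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Fokker--Planck equation $\partial_t\nu=\Delta\nu-\nabla\cdot(b\nu)$ with an arbitrary Borel drift has, for each initial datum, at most one \emph{signed} solution with $1+|b|\in L^2(|\nu_t|dt)$. The proof regards one solution as a solution to many Fokker--Planck equations and rests on an estimate whose constants are the same for all of them. We use this to settle two uniqueness problems. First, for every dimension and every $1<p<\infty$, the Dirichlet operator $\Delta+\frac{\nabla\rho}{\rho}\cdot\nabla$ on $C_c^\infty(\R^d)$ is $L^p(\rho\,dx)$-unique as soon as $\nabla\rho/\rho\in L^{2p}_{\mathrm{loc}}(\rho\,dx)$. In particular, it is essentially self-adjoint under the optimal local $L^4$-condition. Second, for $d\ge2$ and $q<\infty$, distributional solutions in $L^\infty_tL^q_x$ to the advection--diffusion equation on $\T^d$ are unique for all divergence-free drifts in $L^2_tL^p_x$ \emph{if and only if} $2/p+1/q\le1$.
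\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin with a classical consequence of the link between Fokker--Planck equations (FPEs) and stochastic differential equations (SDEs). Let $b:[0,T]\times\R^d\to\R^d$ be Borel, and let $(\nu_t)_{t\in[0,T]}$ be a curve of probability measures which solves
\begin{equation}\label{intro:FPE}
\partial_t\nu_t=\Delta\nu_t-\nabla\cdot(b\,\nu_t)
\end{equation}
and has \emph{finite energy}, i.e.,
\begin{equation}\label{intro:energy}
\int_0^T\!\!\int_{\R^d}\big(1+|b|^2\big)\,d|\nu_t|\,dt<\infty .
\end{equation}
By the superposition principle \cite{Tre16}, the $\nu_t$ are the time marginals of a weak solution to
\begin{equation}\label{intro:SDE}
dX_t=b(t,X_t)\,dt+\sqrt2\,dW_t .
\end{equation}
This solution satisfies $\int_0^T|b(t,X_t)|^2dt<\infty$ a.s., so Girsanov's theorem determines its law. Hence $\nu_0$ determines $\nu$, although no regularity of $b$ is assumed. An analytic uniqueness theory for nonnegative solutions of finite energy is due to Porretta \cite{Por15}, and related stability estimates are proven in \cite{BRS16}.

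\subsubsection*{Signed solutions and two uniqueness problems}
These arguments use positivity. The superposition principle does not apply to signed solutions (compare \cite{AB08}), and after mollification the drift $(b\nu)_\eps/\nu_\eps$ is out of control wherever the positive and negative parts of $\nu$ cancel. Accordingly, the standard uniqueness theorems for signed solutions impose integrability of $b$ with respect to Lebesgue measure, see \cite[Chapter 9]{BKRS15}. The following two problems concern signed solutions and are not covered by those theorems.

The first is the \emph{strong uniqueness problem for Dirichlet operators}, which goes back to \cite{AHS77}. Let $\mu=\rho\,dx$, where $\rho\in W^{1,1}_{\mathrm{loc}}(\R^d)$ and $\rho>0$ a.e., and consider
\[
L=\Delta+\beta\cdot\nabla,\qquad \beta:=\frac{\nabla\rho}{\rho},
\]
on $C_c^\infty(\R^d)$. One calls $L$ \emph{$L^p(\mu)$-unique} if its closure generates a $C_0$-semigroup on $L^p(\mu)$. For $p=2$ this is essential self-adjointness. In dimension one, Eberle \cite{Ebe99,Ebe00} showed that
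\begin{equation}\label{intro:2p}
|\beta|\in L^{2p}_{\mathrm{loc}}(\mu)
\end{equation}
is sufficient for $1<p<\infty$, and that the exponent $2p$ cannot be lowered. To our knowledge, it has remained open whether \eqref{intro:2p} is sufficient for $d\ge2$, even for $p=2$. The closest results are the following.
\begin{itemize}[leftmargin=2em]
\item[$\circ$] Liskevich and Semenov \cite{LS92} proved essential self-adjointness under the \emph{global} condition $|\beta|\in L^4(\mu)$. The global $L^{2p}$-condition is treated for $p>3/2$ in \cite{Lis94}.
\item[$\circ$] Liskevich \cite{Lis99} allowed $|\beta|\in L^4_{\mathrm{loc}}(\mu)$, but assumed in addition a weighted Hardy-type inequality.
\item[$\circ$] Eberle \cite{Ebe99,Ebe00} obtained $L^p$-uniqueness under $|\beta|\in L^r_{\mathrm{loc}}(\mu)$ with the dimension-dependent exponent $r>(1+\frac d2)p$, together with a condition at infinity.
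\item[$\circ$] For locally uniformly positive $\rho$, essential self-adjointness holds if $\rho$ is locally Lipschitz \cite{Wie85}, if $|\beta|\in L^r_{\mathrm{loc}}(dx)$ for some $r>d$ \cite{BKR97}, or if $\rho$ is locally bounded and $|\nabla\rho|\in L^d_{\mathrm{loc}}(dx)$ \cite{Lee21}.
\end{itemize}
For the weaker notions of Markov uniqueness and $L^1$-uniqueness we refer to \cite{RZ94,Sta99}.

The second problem concerns the \emph{advection--diffusion equation}
\begin{equation}\label{intro:AD}
\partial_tu+\nabla\cdot(bu)=\Delta u\quad\text{on }(0,T)\times\T^d,\qquad \nabla\cdot b=0 .
\end{equation}
For $b\in L^2_tL^p_x$, distributional solutions $u\in L^\infty_tL^q_x$ make sense if $\frac1p+\frac1q\le1$. Bonicatto, Ciampa and Crippa \cite{BCC24} proved that they are unique if $\frac1p+\frac1q\le\frac12$, see also \cite{BCC23}. Convex integration gives counterexamples on the line $\frac1p+\frac1q=1$ for $p<d$ \cite{MS20}. The range in between was left as an open question in \cite{BCC24}.

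\subsubsection*{List of main results}
We solve both problems by removing the positivity assumption from the finite energy theory.

\begin{enumerate}[label=\textbf{(\roman*)},leftmargin=*,itemsep=.7em]
\item (Section \ref{sec:scheme}) Signed solutions of finite energy are unique. It suffices that the energy is finite locally.

\begin{theorem}\label{thm:main}
Let $b$ be Borel, and let $(\nu_t)_{t\in[0,T]}$ be a solution to \eqref{intro:FPE} consisting of finite signed measures. Assume that, for every ball $B\subset\R^d$,
\begin{equation}\label{intro:local}
\int_0^T\!\!\int_B|b|^2\,d|\nu_t|\,dt+\int_0^T\!\!\int_{\R^d}\frac{1+|b\cdot x|}{1+|x|^2}\,d|\nu_t|\,dt<\infty .
\end{equation}
Then $\|\nu_t\|\le\|\nu_0\|$ for all $t\in[0,T]$. In particular, for each initial datum there is at most one signed solution satisfying \eqref{intro:local}.
\end{theorem}

Under \eqref{intro:energy}, we also obtain a stability estimate in total variation (Theorem \ref{thm:stability}) and a probabilistic representation of $\nu$ (Theorem \ref{thm:representation}).

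\item (Section \ref{sec:Dirichlet}) Condition \eqref{intro:2p} is sufficient in every dimension.

\begin{theorem}[see Theorem \ref{thm:Dirichlet}]\label{intro:thm-Dirichlet}
Let $d\ge1$, $1<p<\infty$, and let $\rho\in W^{1,1}_{\mathrm{loc}}(\R^d)$ be positive a.e. If $|\nabla\rho|/\rho\in L^{2p}_{\mathrm{loc}}(\mu)$, then $(L,C_c^\infty(\R^d))$ is $L^p(\mu)$-unique. In particular, it is essentially self-adjoint in $L^2(\mu)$ if $|\nabla\rho|/\rho\in L^4_{\mathrm{loc}}(\mu)$.
\end{theorem}

There is no condition at infinity, and $\rho$ need not be locally bounded from above or away from zero. Theorem \ref{thm:Dirichlet} also covers non-symmetric operators.

\item (Section \ref{sec:AD}) We determine the uniqueness threshold for \eqref{intro:AD}.

\begin{theorem}\label{thm:AD}
Let $d\ge2$, $T>0$, and let $p,q\in[1,\infty]$ satisfy $\frac1p+\frac1q\le1$.
\begin{enumerate}[label=\textup{(\alph*)}]
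\item If $\frac2p+\frac1q\le1$, then for every $b\in L^2_tL^p_x$ and every initial datum, \eqref{intro:AD} has at most one distributional solution in $L^\infty_tL^q_x$. Here $\nabla\cdot b=0$ is not needed.
\item If $\frac2p+\frac1q>1$ and $q<\infty$, then there is a divergence-free $b\in L^2_tL^p_x$ for which \eqref{intro:AD} has a nonzero distributional solution in $L^\infty_tL^q_x$ with initial datum $0$.
\end{enumerate}
\end{theorem}

Our counterexample does not cover the endpoint $q=\infty$, $p<2$. For non-uniqueness of bounded solutions we refer to \cite{MS26}.
\end{enumerate}

\subsubsection*{Details on main results}
We now describe the proofs and the origin of their ingredients.

\smallskip
\noindent\textbf{(i) (Section \ref{sec:scheme}; Scheme).}
Our scheme is related to the idea of Abedi, Bechtold and Rehmeier \cite{ABR26} that a curve does not determine its FPE. In their work, one density $u$ solves the equations with coefficients $(a+f/u,\,b+\nabla f/u)$ for many $f$, each of these interpretations carries its own stochastic process, and the result is non-uniqueness. We use a similar freedom to prove uniqueness. Our interpretations differ from theirs in that the diffusion coefficient stays fixed, and the change of drift is compensated by a flux or a source.

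For any bounded vector field $c$, we read \eqref{intro:FPE} as the FPE with drift $c$ and additional flux $(b-c)\nu$. If $\nu^c$ denotes the evolution of $\nu_0$ under the diffusion process with drift $c$, we show that
\begin{equation}\label{intro:estimate}
\|\nu_T-\nu^c_T\|\le\sqrt{\|\nu_0\|\,E_c}+E_c,\qquad E_c:=\int_0^T\!\!\int|b-c|^2\,d|\nu_t|\,dt .
\end{equation}
No norm of $c$ appears here, so we may let $c$ approach $b$. Behind \eqref{intro:estimate} is a self-improving inequality for the integrals of $|\nu|$ against functions with bounded potential. It uses the classical fact that bounded martingales belong to BMO, see \cite{Kaz94}. A related closure property of potentials appears in \cite{MV95}.

\smallskip
\noindent\textbf{(ii) (Section \ref{sec:Dirichlet}; Dirichlet operators).}
A second family of interpretations, with drifts $b+2\nabla\zeta/\zeta$, turns \eqref{intro:estimate} into a local Kato inequality for signed solutions of finite energy. That an inequality of this type is the key to $L^p$-uniqueness was emphasized by Eberle \cite{Ebe00}. If $h\in L^{p'}(\mu)$ annihilates the range of $1-L$, then by H\"older's inequality \eqref{intro:2p} gives $h\mu$ locally finite energy. Thus $|h|$ is a subsolution, and a Caccioppoli estimate shows $h=0$.

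\smallskip
\noindent\textbf{(iii) (Section \ref{sec:AD}; Advection--diffusion equation).}
Part (a) follows from H\"older's inequality. For (b), we create equal amounts of positive and negative mass on a line, at a Cantor set of times, and pull them apart faster than diffusion can mix them. Hierarchies of sliding squares have been used for the transport equation in \cite{Kum24}, and the separation of odd solutions by a supercritical drift in \cite{SVZ13}. Stochastic trajectories are compared with deterministic ones in \cite{CCS23,MS26}. In our construction, the $L^q$-bound comes from Nash's estimate and the dimension of the Cantor set.

\subsubsection*{Organization of the paper}
\textbf{Section \ref{sec:prelim}} fixes the notion of solution and recalls facts on bounded drifts. In \textbf{Section \ref{sec:scheme}}, we carry out the scheme and prove Theorem \ref{thm:main}. \textbf{Sections \ref{sec:Dirichlet}} and \textbf{\ref{sec:AD}} contain the two applications and can be read independently.

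\subsubsection*{Notation}
Throughout, $\X$ is $\R^d$ or $\T^d=\R^d/\mathbb Z^d$, $T>0$, and $Q:=(0,T)\times\X$. We set $L_b:=\Delta+b\cdot\nabla$, and $W$ is a standard Brownian motion.

\emph{Function spaces.} We write $p'$ for the conjugate exponent of $p$, $L^r_tL^p_x:=L^r(0,T;L^p(\X))$, and $\|\cdot\|_\infty$ for the supremum norm. The heat semigroup is $P_t:=e^{t\Delta}$. Its kernel $g_t$ satisfies $\|\nabla g_t\|_{L^1}\le C_dt^{-1/2}$, and
\begin{equation}\label{eq:heat}
\|\nabla P_t\varphi\|_\infty\le t^{-1/2}\|\varphi\|_\infty .
\end{equation}

\emph{Measures.} For a signed Radon measure $\nu$, $|\nu|$ is its variation and $\|\nu\|:=|\nu|(\X)$. Absolutely continuous measures are identified with Borel versions of their densities. We set $\sgn0:=0$.

\section{Preliminaries on Fokker--Planck equations and backward equations}\label{sec:prelim}

\subsection{Signed solutions}
Let $b:[0,T]\times\X\to\R^d$ be Borel, and let $(f_t)_{t\in[0,T]}$ be a Borel family of signed Radon measures on $\X$. We consider
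\begin{equation}\label{eq:FPE}
\partial_t\nu_t=\Delta\nu_t-\nabla\cdot(b\,\nu_t)+f_t .
\end{equation}

\begin{definition}\label{def:sol}
A \emph{solution} to \eqref{eq:FPE} is a Borel family $(\nu_t)_{t\in[0,T]}$ of signed Radon measures such that $\int_0^T\big(|f_t|(B)+\int_B(1+|b|)\,d|\nu_t|\big)dt<\infty$ for all compact $B\subseteq\X$, and
\begin{equation}\label{eq:weak}
\int\varphi\,d\nu_t=\int\varphi\,d\nu_0+\int_0^t\!\!\int L_b\varphi\,d\nu_s\,ds+\int_0^t\!\!\int\varphi\,df_s\,ds
\end{equation}
for all $t\in[0,T]$ and $\varphi\in C_c^\infty(\X)$. It has \emph{locally finite energy} if $\int_0^T\!\int_B|b|^2d|\nu_t|dt<\infty$ for all compact $B$. It has \emph{finite energy} if every $\nu_t$ is finite and
\[
\int_0^T\Big(\|f_t\|+\int\big(1+|b|^2\big)\,d|\nu_t|\Big)dt<\infty .
\]
\end{definition}

For fixed $b$ and $f=0$, the solutions of finite energy form a vector space, and so do the solutions satisfying \eqref{intro:local}. We need the following form of Duhamel's formula.

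\begin{lemma}\label{lem:Duhamel}
Let $\nu$ be a solution to \eqref{eq:FPE} of finite energy. Then there is $v\in L^1(Q)$ with $\nu_t=v(t,x)dx$ for a.e.\ $t$. Moreover, for $\varphi\in C_c^\infty(\X)$, bounded Borel $k:Q\to\R$, and
$\psi(s):=P_{T-s}\varphi+\int_s^TP_{t-s}k(t)\,dt$,
\begin{equation}\label{eq:Duhamel}
\int\varphi\,d\nu_T+\int_Qk\,v=\int\psi(0)\,d\nu_0+\int_0^T\!\!\int\psi(s)\,df_s\,ds+\int_Qb\cdot\nabla\psi\;v .
\end{equation}
\end{lemma}

\begin{proof}
By a cut-off argument and Fubini's theorem, \eqref{eq:weak} extends in the usual way to time-dependent smooth test functions which are bounded together with their derivatives. The test function $(s,x)\mapsto P_{t-s}\varphi(x)$ gives
\begin{equation}\label{eq:mild-forward}
\int\varphi\,d\nu_t=\int P_t\varphi\,d\nu_0+\int_0^t\!\!\int P_{t-s}\varphi\,df_s\,ds+\int_0^t\!\!\int b\cdot\nabla P_{t-s}\varphi\,d\nu_s\,ds .
\end{equation}
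The function $t\mapsto\int_0^t(t-s)^{-1/2}\int|b|\,d|\nu_s|\,ds$ is integrable on $(0,T)$. Hence
\[
v(t):=g_t*\nu_0+\int_0^tg_{t-s}*f_s\,ds-\sum_{i=1}^d\int_0^t\partial_ig_{t-s}*(b_i\nu_s)\,ds
\]
converges absolutely in $L^1(Q)$. By \eqref{eq:mild-forward}, it is the density of $\nu_t$ for a.e.\ $t$. Multiplying this formula by $k$, integrating over $Q$, and adding \eqref{eq:mild-forward} for $t=T$ yields \eqref{eq:Duhamel}.
\end{proof}

\subsection{Backward equations with bounded drift}
Let $c:[0,T]\times\X\to\R^d$ be bounded and Borel. By Girsanov's theorem, the SDE \eqref{intro:SDE} with drift $c$ has a unique solution in law from every starting point $(s,x)$, and these solutions form a Markov family. We denote the corresponding expectations by $\E^c_{s,x}$. The \emph{potential} of a bounded Borel function $k$ is
\[
G_ck(s,x):=\E^c_{s,x}\int_s^Tk(t,X_t)\,dt .
\]

\begin{lemma}\label{lem:backward}
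Let $\varphi\in C_c^\infty(\X)$, let $k:Q\to\R$ be bounded and Borel, and set
\begin{equation}\label{eq:psi}
\psi(s,x):=\E^c_{s,x}\varphi(X_T)+G_ck(s,x).
\end{equation}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The functions $\psi$ and $\nabla\psi$ are bounded and continuous, and
\begin{equation}\label{eq:mild}
\psi(s)=P_{T-s}\varphi+\int_s^TP_{t-s}\big(k+c\cdot\nabla\psi\big)(t)\,dt .
\end{equation}
\item $G_c\big(|\nabla\psi|^2\big)\le\frac12\|\varphi\|_\infty^2+G_c(\psi k)$.
\item If $\varphi=0$, $|\psi|\le1$, and $|k|\le R$ for some $R>16\|c\|_\infty^2$, then $|\nabla\psi|^2\le36R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the space of functions on $[0,T]\times\X$ which are bounded and continuous together with their spatial gradient, with norm $\sup_se^{-\lambda(T-s)}(\|\psi(s)\|_\infty+\|\nabla\psi(s)\|_\infty)$. By \eqref{eq:heat}, the right-hand side of \eqref{eq:mild} defines a contraction on this space for large $\lambda$. Let $\psi$ be its fixed point. By the $L^r$-theory of the heat equation, $\partial_t\psi$ and $\nabla^2\psi$ belong to $L^r((0,T)\times B)$ for all $r<\infty$ and all balls $B$, and $\partial_t\psi+L_c\psi=-k$ a.e. It\^o's formula holds for such functions \cite[Section 2.10]{Kry80} and gives
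\[
d\psi(t,X_t)=-k(t,X_t)\,dt+\sqrt2\,\nabla\psi(t,X_t)\cdot dW_t .
\]
Taking expectations shows that the fixed point equals \eqref{eq:psi}, which proves (i). It\^o's formula for $\psi(t,X_t)^2$ gives
\[
\E^c_{s,x}\varphi(X_T)^2=\psi(s,x)^2-2G_c(\psi k)(s,x)+2G_c\big(|\nabla\psi|^2\big)(s,x),
\]
and (ii) follows.

For (iii), extend $\psi$, $k$ and $c$ by zero to $t>T$, and set $D:=\|\nabla\psi\|_\infty<\infty$. By \eqref{eq:mild},
\[
\psi(s)=P_{1/R}\psi(s+\tfrac1R)+\int_s^{s+1/R}P_{t-s}\big(k+c\cdot\nabla\psi\big)(t)\,dt .
\]
Thus \eqref{eq:heat} yields $D\le\sqrt R+2R^{-1/2}(R+\|c\|_\infty D)\le3\sqrt R+D/2$, i.e., $D\le6\sqrt R$.
\end{proof}

\section{From many Fokker--Planck interpretations to one solution}\label{sec:scheme}

\noindent\textbf{Scheme.} Given a signed solution $\nu$ to \eqref{eq:FPE}, we proceed as follows.
\begin{enumerate}
\item Rewrite the equation with other drifts, without leaving the class of solutions of finite energy.
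\item For each bounded drift, estimate the resulting error term, with constants that do not depend on this drift.
\item Vary the interpretation to obtain uniqueness, a representation formula, and a Kato inequality.
\end{enumerate}

\subsection{Step (1): From one FPE to many}

\begin{lemma}\label{lem:many}
Let $\nu$ be a solution to \eqref{eq:FPE}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Assume that $\nu$ has finite energy, and let $v$ be its density. Then for every bounded Borel vector field $c$ and all $\varphi,k,\psi$ as in Lemma \ref{lem:backward},
\begin{equation}\label{eq:duality}
\int\varphi\,d\nu_T+\int_Qk\,v=\int\psi(0)\,d\nu_0+\int_0^T\!\!\int\psi(s)\,df_s\,ds+\int_Q(b-c)\cdot\nabla\psi\;v .
\end{equation}
\item Assume that $\nu$ has locally finite energy. Let $0\le\zeta\in C_c^\infty(\X)$ and $\lambda\in\R$. Then $\hat\nu_t:=e^{\lambda t}\zeta\nu_t$ is a solution of finite energy to the FPE with drift and source
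\[
\hat b:=b+2\frac{\nabla\zeta}{\zeta},\qquad \hat f_t:=e^{\lambda t}\big(\zeta f_t+(\lambda\zeta+L_b\zeta)\,\nu_t\big),
\]
where $\nabla\zeta/\zeta:=0$ on $\{\zeta=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:mild}, Lemma \ref{lem:Duhamel} applies with $k+c\cdot\nabla\psi$ in place of $k$.

(ii) Since $\zeta\ge0$, Taylor's formula gives $|\nabla\zeta|^2\le2\|\nabla^2\zeta\|_\infty\,\zeta$. Therefore $\zeta|\hat b|^2\le C(1+|b|^2)\one_{\operatorname{supp}\zeta}$, which implies the required integrability. It also follows that $\nabla\zeta=0$ on $\{\zeta=0\}$, so that
\[
L_b(\zeta\varphi)=\zeta L_{\hat b}\varphi+\varphi L_b\zeta
\]
holds everywhere. Now \eqref{eq:weak} with test function $\zeta\varphi$ is the claim for $\lambda=0$. The general case follows from the product rule in $t$.
\end{proof}

\subsection{Step (2): From one interpretation to one estimate}
In this subsection, $\nu$ is a solution to \eqref{eq:FPE} of finite energy with density $v$, and $c$ is a bounded Borel vector field. We set
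\[
M:=\|\nu_0\|+\int_0^T\|f_t\|\,dt,\qquad E_c:=\int_Q|b-c|^2\,|v| .
\]
Both numbers are finite. To bound the last term in \eqref{eq:duality}, we have to control $\int_Q|\nabla\psi|^2|v|$. For $v\ge0$ one would test the equation with $\psi^2$, but in general this only gives access to $\int_Q|\nabla\psi|^2v$. The next proposition replaces that argument and is the main point of the paper.

\begin{proposition}\label{prop:key}
For every bounded Borel function $\kappa\ge0$ with $G_c\kappa\le1$,
\[
\int_Q\kappa\,|v|\le\big(\sqrt M+\sqrt{E_c}\big)^2 .
\]
\end{proposition}

\begin{proof}
For $R>16\|c\|_\infty^2$, define
\[
N(R):=\sup\Big\{\int_Q\kappa\,|v|\;:\;\kappa\text{ Borel},\ 0\le\kappa\le R,\ G_c\kappa\le1\Big\}.
\]
This function is nondecreasing, and
\begin{equation}\label{eq:trivial}
N(R)\le R\,\|v\|_{L^1(Q)} .
\end{equation}

\smallskip\noindent\textbf{Step 1} (A recursive inequality).
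Let $\kappa$ be admissible for $N(R)$, and set $k:=\kappa\sgn v$ and $\psi:=G_ck$. Then $|\psi|\le G_c\kappa\le1$. By Lemma \ref{lem:backward} (ii) and (iii),
\[
G_c\big(|\nabla\psi|^2\big)\le G_c(\psi k)\le G_c\kappa\le1,\qquad |\nabla\psi|^2\le36R .
\]
So $|\nabla\psi|^2$ is admissible for $N(36R)$. By \eqref{eq:duality} with $\varphi=0$ and the Cauchy--Schwarz inequality,
\[
\int_Q\kappa\,|v|=\int_Qk\,v\le M+\Big(E_c\int_Q|\nabla\psi|^2|v|\Big)^{1/2}.
\]
Taking the supremum over $\kappa$, we obtain
\begin{equation}\label{eq:recursion}
N(R)\le M+\sqrt{E_c\,N(36R)} .
\end{equation}

\smallskip\noindent\textbf{Step 2} ($N$ is bounded).
By Young's inequality, \eqref{eq:recursion} gives $N(R)\le M+18E_c+\frac1{72}N(36R)$. We iterate this $j$ times and use \eqref{eq:trivial}:
\[
N(R)\le2(M+18E_c)+72^{-j}N(36^jR)\le2(M+18E_c)+2^{-j}R\,\|v\|_{L^1(Q)} .
\]
Letting $j\to\infty$ shows that $N_\infty:=\sup_RN(R)$ is finite.

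\smallskip\noindent\textbf{Step 3} (Conclusion).
By \eqref{eq:recursion}, $N_\infty\le M+\sqrt{E_cN_\infty}$. Since $N_\infty<\infty$, this implies
\[
\sqrt{N_\infty}\le\tfrac12\big(\sqrt{E_c}+\sqrt{E_c+4M}\big)\le\sqrt{E_c}+\sqrt M .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:error}
Let $\varphi,k,\psi$ be as in Lemma \ref{lem:backward}, with $|\varphi|\le1$ and $\psi k\le0$. Then
\[
\Big|\int_Q(b-c)\cdot\nabla\psi\;v\Big|\le\sqrt{ME_c}+E_c .
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lem:backward} (i) and (ii), Proposition \ref{prop:key} applies to $\kappa=|\nabla\psi|^2$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Step (3): From many estimates to one solution}
For bounded Borel $c$, define the signed measure $\nu^c_T$ by
\[
\int\varphi\,d\nu^c_T:=\int\E^c_{0,x}\varphi(X_T)\,\nu_0(dx)+\int_0^T\!\!\int\E^c_{s,x}\varphi(X_T)\,f_s(dx)\,ds .
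\]
It depends only on $c$, $\nu_0$ and $f$, and satisfies $\|\nu_T^c\|\le M$.

\begin{theorem}\label{thm:stability}
Let $\nu$ be a solution to \eqref{eq:FPE} of finite energy. Then
\begin{equation}\label{eq:stability}
\|\nu_T-\nu^c_T\|\le\sqrt{ME_c}+E_c
\end{equation}
for every bounded Borel vector field $c$, and
\begin{equation}\label{eq:contraction}
\|\nu_t\|\le\|\nu_0\|+\int_0^t\|f_s\|\,ds\qquad\text{for all }t\in[0,T].
\end{equation}
\end{theorem}

\begin{proof}
Combine \eqref{eq:duality} and Corollary \ref{cor:error} for $k=0$, and take the supremum over $\varphi\in C_c^\infty(\X)$ with $|\varphi|\le1$. This gives \eqref{eq:stability}. For $b_n:=b\one_{\{|b|\le n\}}$, dominated convergence yields $E_{b_n}\to0$. Hence \eqref{eq:stability} implies $\|\nu_T\|\le M$. The same argument on $[0,t]$ proves \eqref{eq:contraction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\zeta_0:[0,\infty)\to[0,1]$ be smooth and nonincreasing, with $\zeta_0=1$ on $[0,1]$ and $\zeta_0=0$ on $[2,\infty)$. For $R\ge1$, set
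\begin{equation}\label{eq:cutoff}
\zeta_R(x):=\zeta_0(|x|/R).
\end{equation}
By Lemma \ref{lem:many} (ii) with $\lambda=0$ and by \eqref{eq:contraction},
\[
\|\zeta_R\nu_t\|\le\|\nu_0\|+\int_0^T\!\!\int|L_b\zeta_R|\,d|\nu_s|\,ds
\le\|\nu_0\|+C\int_0^T\!\!\int_{\{|x|\ge R\}}\frac{1+|b\cdot x|}{1+|x|^2}\,d|\nu_s|\,ds,
\]
with $C$ independent of $R$. Letting $R\to\infty$ gives $\|\nu_t\|\le\|\nu_0\|$. Uniqueness follows by applying this to the difference of two solutions.
\end{proof}

Next we identify the solution. For $x\in\X$, let $Y^x_t:=x+\sqrt2W_t$ and $A^x_t:=\int_0^t|b(s,Y^x_s)|^2ds$, and set
\[
Z^x_t:=\exp\Big(\frac1{\sqrt2}\int_0^tb(s,Y^x_s)\cdot dW_s-\frac14A^x_t\Big)\quad\text{on }\{A^x_t<\infty\},\qquad Z^x_t:=0\quad\text{otherwise}.
\]
On $\{A^x_t<\infty\}$, the stochastic integral is the limit in probability of the integrals of $b_n=b\one_{\{|b|\le n\}}$. Thus $Z^x_t$ is the Girsanov weight of \eqref{intro:SDE}, with paths of infinite energy discarded. The following formula serves as a superposition principle for signed solutions.

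\begin{theorem}\label{thm:representation}
Let $\nu$ be a solution to \eqref{eq:FPE} of finite energy with $f=0$. Then
\[
\int\varphi\,d\nu_t=\int\E\big[Z^x_t\,\varphi(Y^x_t)\big]\,\nu_0(dx)\qquad\text{for all }t\in[0,T],\ \varphi\in C_c^\infty(\X).
\]
In particular, $\nu_0\ge0$ implies $\nu_t\ge0$.
\end{theorem}

\begin{proof}
We may assume $t=T$ and $|\varphi|\le1$. Let $Z^{x,n}$ and $A^{x,n}$ be defined as $Z_T^x$ and $A^x_T$, with $b_n$ in place of $b$. For $\delta>0$, set
\[
\psi(s,x):=\E^{b_n}_{s,x}\Big[\exp\Big(-\delta\int_s^T|b_n(t,X_t)|^2dt\Big)\varphi(X_T)\Big].
\]
By the Markov property, $\psi$ is of the form \eqref{eq:psi} with $c=b_n$ and $k=-\delta|b_n|^2\psi$. In particular, $\psi k\le0$. By Girsanov's theorem, $\psi(0,x)=\E[H^{x,n}\varphi(Y^x_T)]$, where $H^{x,n}:=Z^{x,n}e^{-\delta A^{x,n}}$. Hence \eqref{eq:duality} and Corollary \ref{cor:error} give
\begin{equation}\label{eq:killed}
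\Big|\int\varphi\,d\nu_T-\int\E\big[H^{x,n}\varphi(Y^x_T)\big]\,\nu_0(dx)\Big|\le\delta\int_Q|b|^2|v|+\sqrt{ME_{b_n}}+E_{b_n}.
\end{equation}

For fixed $x$, we have $H^{x,n}\to Z^x_Te^{-\delta A^x_T}$ in probability. On $\{A^x_T<\infty\}$ this holds by the definition of $Z_T^x$. On the complement it holds because $A^{x,n}\to\infty$ and $\E Z^{x,n}=1$. Moreover, $(H^{x,n})^{1+4\delta}$ is the Girsanov weight of the drift $(1+4\delta)b_n$ and so has expectation $1$. Therefore the convergence holds in $L^1$. Finally, $\E H^{x,n}\le1$, and $\E Z^x_T\le1$ by Fatou's lemma. By dominated convergence, we may let first $n\to\infty$ and then $\delta\to0$ in \eqref{eq:killed}.
\end{proof}

We close this section with the Kato inequality needed for Dirichlet operators.

\begin{proposition}\label{prop:Kato}
Let $b:\R^d\to\R^d$ and $V,v:\R^d\to\R$ be Borel, with $(1+|b|^2+|V|)\,v\in L^1_{\mathrm{loc}}(\R^d)$. If $\Delta v-\nabla\cdot(bv)=Vv$ in the sense of distributions, then, in the same sense,
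\[
\Delta|v|-\nabla\cdot(b|v|)\ge V|v| .
\]
\end{proposition}

\begin{proof}
The constant curve $\nu_t=v\,dx$ is a solution to \eqref{eq:FPE} of locally finite energy with $f=-Vv$. Let $0\le\zeta\in C_c^\infty(\R^d)$ and $g:=(\zeta V-L_b\zeta)v\in L^1(\R^d)$. Since $\nabla\zeta$ and $\nabla^2\zeta$ vanish a.e.\ on $\{\zeta=0\}$, we have $g=0$ a.e.\ on $\{\zeta v=0\}$.

Let $\lambda>0$. By Lemma \ref{lem:many} (ii), $e^{\lambda t}\zeta v$ is a solution of finite energy to an FPE with source $e^{\lambda t}(\lambda\zeta v-g)$. Thus \eqref{eq:contraction} reads
\[
e^{\lambda T}\|\zeta v\|_{L^1}\le\|\zeta v\|_{L^1}+\frac{e^{\lambda T}-1}{\lambda}\,\|\lambda\zeta v-g\|_{L^1},
\]
that is,
\[
\int\big(|\lambda\zeta v-g|-|\lambda\zeta v|\big)\,dx\ge0 .
\]
The integrand is dominated by $|g|$ and converges a.e.\ to $-g\sgn v$ as $\lambda\to\infty$. We obtain $\int(L_b\zeta-\zeta V)|v|\,dx\ge0$, which is the claim.
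\end{proof}

\section{Dirichlet operators}\label{sec:Dirichlet}

In this section, $\rho\in W^{1,1}_{\mathrm{loc}}(\R^d)$ is positive a.e., $\mu=\rho\,dx$, and $\beta=\nabla\rho/\rho$. We allow a non-symmetric part $\alpha$ of the drift. Theorem \ref{intro:thm-Dirichlet} is the case $\alpha=0$ of the following result.

\begin{theorem}\label{thm:Dirichlet}
Let $1<p<\infty$, and let $\alpha:\R^d\to\R^d$ be Borel. Assume that $|\alpha|,|\beta|\in L^{2p}_{\mathrm{loc}}(\mu)$, that $\nabla\cdot(\rho\alpha)=0$ in the sense of distributions, and that
\begin{equation}\label{eq:growth}
\alpha(x)\cdot x\ge-C_0\,(1+|x|^2)\quad\text{a.e.}
\end{equation}
for some constant $C_0$. Set $b:=\beta+\alpha$. Then the closure of $(L_b,C_c^\infty(\R^d))$ in $L^p(\mu)$ generates a $C_0$-semigroup of contractions.
\end{theorem}

\begin{proof}
We write $q:=p'$ and divide the proof into four steps.

\smallskip\noindent\textbf{Step 1} (Reduction to a nonnegative subsolution).
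Since $\rho b-\nabla\rho$ is divergence-free, $\int L_b\varphi\,d\mu=0$ for all $\varphi\in C_c^\infty(\R^d)$. Apply this to $\Phi(\varphi)$, where $\Phi(s)=(s^2+\eps)^{p/2}-\eps^{p/2}$. As $\Phi$ is convex, we get $\int\Phi'(\varphi)L_b\varphi\,d\mu\le0$. Letting $\eps\to0$ shows that $L_b$ is dissipative in $L^p(\mu)$. By the Lumer--Phillips theorem, it remains to prove that $(1-L_b)C_c^\infty(\R^d)$ is dense in $L^p(\mu)$.

Let $h_0\in L^q(\mu)$ annihilate this subspace. Then $v:=h_0\rho$ solves $\Delta v-\nabla\cdot(bv)=v$. For every ball $B$, H\"older's inequality gives
\[
\int_B\big(1+|b|^2\big)|v|\,dx\le\big\|1+|b|^2\big\|_{L^p(B;\mu)}\,\|h_0\|_{L^q(\mu)}<\infty .
\]
By Proposition \ref{prop:Kato}, $h:=|h_0|$ satisfies
\begin{equation}\label{eq:sub}
h\rho\le\nabla\cdot\big(\nabla(h\rho)-b\,h\rho\big)
\end{equation}
in the sense of distributions. We have to show that $h=0$.

\smallskip\noindent\textbf{Step 2} (Regularization).
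Let the subscript $\eps$ denote convolution with a standard compactly supported mollifier. Then $\rho_\eps>0$ everywhere. We write
\[
\langle g\rangle:=\frac{(g\rho)_\eps}{\rho_\eps},
\]
suppressing the dependence on $\eps$. At each point, $\langle g\rangle$ is the average of $g$ with respect to a probability measure. For $g\in L^1_{\mathrm{loc}}(\mu)$ it is smooth and converges to $g$ a.e.\ as $\eps\to0$. Set
\[
r:=\langle bh\rangle-\langle b\rangle\langle h\rangle,\qquad j:=\nabla\langle h\rangle-r .
\]
Since $\nabla\rho_\eps=\rho_\eps\langle\beta\rangle$, we have $\nabla(h\rho)_\eps-(bh\rho)_\eps=\rho_\eps j-\rho_\eps\langle\alpha\rangle\langle h\rangle$. Moreover, $\rho_\eps\langle\alpha\rangle$ is divergence-free. Thus mollifying \eqref{eq:sub} gives the pointwise inequality
\begin{equation}\label{eq:sub-eps}
\rho_\eps\langle h\rangle\le\nabla\cdot(\rho_\eps j)-\rho_\eps\langle\alpha\rangle\cdot\nabla\langle h\rangle .
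\end{equation}

For $s\ge0$, let $\theta(s):=\log(1+s^q)$ and $\Theta(s):=\int_0^s\theta$. Since $q>1$, inspecting $s\le1$ and $s\ge1$ separately shows that, for some $C_q<\infty$,
\begin{equation}\label{eq:theta}
s\,\theta'(s)\le q,\qquad \theta(s)^2\le C_q\,s^q\,\theta'(s),\qquad \Theta(s)\le C_q\min\big(s^q,s^{(q+1)/2}\big).
\end{equation}
Let $\chi\in C_c^\infty(\R^d)$. We multiply \eqref{eq:sub-eps} by $\chi^2\theta(\langle h\rangle)$ and integrate by parts. With $\theta,\theta',\Theta$ evaluated at $\langle h\rangle$, this gives
\[
\int\chi^2\theta\,\langle h\rangle\,\rho_\eps\,dx\le\int\Big(-\chi^2\theta'\,j\cdot(j+r)-2\chi\theta\,\nabla\chi\cdot j+\Theta\,\langle\alpha\rangle\cdot\nabla(\chi^2)\Big)\rho_\eps\,dx .
\]
We have $-j\cdot(j+r)\le\frac12(|r|^2-|j|^2)$. By \eqref{eq:theta}, we also have
\[
2|\chi\theta\,\nabla\chi\cdot j|\le\tfrac12\chi^2\theta'|j|^2+2C_q|\nabla\chi|^2\langle h\rangle^q .
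\]
The terms containing $|j|^2$ cancel, and we are left with
\begin{equation}\label{eq:Cacc-eps}
\int\chi^2\theta\,\langle h\rangle\,\rho_\eps\,dx\le\int\Big(\tfrac12\chi^2\theta'|r|^2+2C_q|\nabla\chi|^2\langle h\rangle^q+\Theta\,\langle\alpha\rangle\cdot\nabla(\chi^2)\Big)\rho_\eps\,dx .
\end{equation}

\smallskip\noindent\textbf{Step 3} (The limit $\eps\to0$).
Let $F:=h^q+|b|^{2p}+|\alpha|^{2p}\in L^1_{\mathrm{loc}}(\mu)$. By the inequalities of Cauchy--Schwarz, Young and Jensen,
\[
|r|^2\le2\langle h\rangle\Big(\langle|b|^2h\rangle+\langle|b|^2\rangle\langle h\rangle\Big)\le4\langle h\rangle\langle F\rangle .
\]
Together with \eqref{eq:theta}, this yields
\[
\theta'|r|^2\le4q\langle F\rangle,\qquad \langle h\rangle^q\le\langle F\rangle,\qquad
\Theta\,|\langle\alpha\rangle|\le C_q\big(\langle h\rangle^q+\langle h\rangle\langle|\alpha|^2\rangle\big)\le2C_q\langle F\rangle .
\]
Since $\langle F\rangle\rho_\eps=(F\rho)_\eps$ converges in $L^1_{\mathrm{loc}}(\R^d)$, the integrands on the right-hand side of \eqref{eq:Cacc-eps} are uniformly integrable. Furthermore, $r\to0$ a.e. We apply Vitali's theorem on the right and Fatou's lemma on the left to get
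\begin{equation}\label{eq:Cacc}
\int\chi^2\,h\,\theta(h)\,d\mu\le\int\Big(2C_q|\nabla\chi|^2h^q+\Theta(h)\,\alpha\cdot\nabla(\chi^2)\Big)d\mu .
\end{equation}

\smallskip\noindent\textbf{Step 4} (Removing the cut-off).
Choose $\chi=\zeta_R$ from \eqref{eq:cutoff}. Then $\nabla(\chi^2)(x)$ is a nonpositive multiple of $x$, has length at most $C/R$, and vanishes unless $R\le|x|\le2R$. By \eqref{eq:growth}, $\alpha\cdot\nabla(\chi^2)\le C\one_{\{|x|\ge R\}}$ with $C$ independent of $R\ge1$. By \eqref{eq:theta}, the right-hand side of \eqref{eq:Cacc} is therefore at most $C\int_{\{|x|\ge R\}}h^q\,d\mu$. This tends to $0$ as $R\to\infty$, so $h=0$.
\end{proof}

\begin{remark}[Optimality]
We recall the standard example showing that the exponent $2p$ cannot be lowered, see \cite{Ebe99}. Let $d=1$ and $\rho(x)=|x|^\gamma$ with $\max(1,p-1)<\gamma<2p-1$. Then $\beta=\gamma/x$ belongs to $L^r_{\mathrm{loc}}(\mu)$ for all $r<\gamma+1$, and $\gamma+1$ may be arbitrarily close to $2p$. With the modified Bessel function $K_a$ of order $a=(\gamma-1)/2$, set $h(x):=\sgn(x)|x|^{-a}K_a(|x|)$. Then $(\rho h')'=\rho h$ for $x\ne0$, and $h$ decays exponentially. Near $0$, $|h|$ is comparable to $|x|^{1-\gamma}$, so $h\in L^{p'}(\mu)$. As $x\to0$, $\rho h$ tends to $0$, and the even function $\rho h'$ has a finite limit. Integration by parts now shows that $h$ annihilates $(1-L)C_c^\infty(\R)$.
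\end{remark}

\section{Advection--diffusion equation}\label{sec:AD}

Let $\frac1p+\frac1q\le1$ and $b\in L^2_tL^p_x$. A function $u\in L^\infty_tL^q_x$ is a \emph{distributional solution} to \eqref{intro:AD} with initial datum $u_0$ if
\begin{equation}\label{eq:AD-weak}
\int_Qu\,(\partial_t\phi+L_b\phi)+\int_{\T^d}u_0\,\phi(0)\,dx=0\qquad\text{for all }\phi\in C_c^\infty([0,T)\times\T^d).
\end{equation}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:AD} \textup{(a)}]
Let $u$ be the difference of two solutions with the same initial datum. After a modification on a null set of times, $t\mapsto u(t,x)dx$ is a weakly continuous curve of finite signed measures. It solves \eqref{eq:FPE} in the sense of Definition \ref{def:sol}, with $\nu_0=0$ and $f=0$. Since $\frac2p+\frac1q\le1$,
\[
\int_Q|b|^2|u|\le\|b\|_{L^2_tL^p_x}^2\,\|u\|_{L^\infty_tL^q_x}<\infty .
\]
Hence $u=0$ by \eqref{eq:contraction}.
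\end{proof}

\subsection{Construction of the drift}
We turn to part (b), so $1<q<\infty$ and $q'\le p<2q'$. It suffices to treat $d=2$. For $d>2$, one extends $u$ and $b$ constantly in the remaining variables and sets $b_3=\dots=b_d=0$.

\smallskip\noindent\textbf{Parameters.}
Fix $\sigma$ with $1/q'<\sigma<\min(1,2/p)$. For a sufficiently large $m\in\N$, the integers $K:=3m$ and $n:=\lceil K^{2\sigma}\rceil$ satisfy $n\le m^2$ and $K^{2/q'}<n<K^{4/p}$. We can therefore choose $\lambda$ slightly smaller than $K^{-2}$ such that
\begin{equation}\label{eq:parameters}
\lambda K^2<1,\qquad nK^{-2-4/p}<\lambda,\qquad n\lambda^{1/q'}>1 .
\end{equation}
Note that $2n\lambda<1$. The three conditions in \eqref{eq:parameters} will control the noise, the drift, and the solution, respectively. The length and time scales are
\[
\ell_k:=\tfrac12K^{-k},\qquad \tau_k:=\tau_0\lambda^k,\qquad k\ge0 .
\]
By the first condition in \eqref{eq:parameters}, we may take $\tau_0\in(0,T)$ so small that
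\begin{equation}\label{eq:tau0}
\sum_{k\ge1}\frac{144\,\tau_{k-1}}{\ell_k^2}\le\frac14 .
\end{equation}

\smallskip\noindent\textbf{Cells.}
For an open square $S$, let $S^*$ be the concentric closed square with one third of its side length. We define cells $I\times S$ recursively. In generation $k$, $I=[t_0,t_0+\tau_k)$ is a time interval, and $S$ is an open square of side length $\ell_k$ whose left edge lies on the axis $\{x_1=0\}$. The only cell of generation $0$ is $[0,\tau_0)\times S^{(0)}$, where $S^{(0)}:=(0,\frac12)^2$.

Given a cell $I\times S$ of generation $k$, divide $S$ into a grid of $K^2$ open squares of side length $\ell_{k+1}$. Exactly $m^2$ of them lie in $S^*$. Among these we pick $n$ distinct \emph{destinations} $D_1,\dots,D_n$, ordered so that their distance from the axis is nonincreasing. Let $S_i$ be the leftmost grid square in the row of $D_i$, and set
\[
I_i:=t_0+\tau_{k+1}\,[2i-2,2i-1),\qquad J_i:=t_0+\tau_{k+1}\,[2i-1,2i).
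\]
These intervals are contained in $I$, because $2n\lambda<1$. The \emph{children} of $I\times S$ are the cells $I_i\times S_i$, $1\le i\le n$. We call $J_i$ the \emph{sliding interval} of the $i$-th child. There are $n^k$ cells of generation $k$, and their time intervals are pairwise disjoint. The sliding intervals of all cells of all generations are pairwise disjoint as well. Those which meet $I$ are exactly the sliding intervals of the strict descendants of $I\times S$.

\smallskip\noindent\textbf{The vector field.}
Fix a divergence-free $U\in C_c^\infty((-\frac12,\frac12)^2;\R^2)$ with $U=(1,0)$ on $[-\frac13,\frac13]^2$, obtained by cutting off a linear stream function. Consider a cell of generation $k\ge1$ with square $S$, destination $D$ and sliding interval $J$. Let $z=(z_1,z_2):\bar J\to\R^2$ be a smooth monotone horizontal path from the center of $S$ to the center of $D$, such that $\dot z$ vanishes near the endpoints of $J$ and $|\dot z|\le2K\ell_k/\tau_k$. To this cell we associate the field
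\begin{equation}\label{eq:field}
(t,x)\mapsto\one_J(t)\,\dot z_1(t)\,U\Big(\frac{x-z(t)}{\ell_k}\Big).
\end{equation}
It is supported in the \emph{sliding square} $z(t)+\ell_k(-\frac12,\frac12)^2$, which stays inside the square of the parent cell.

Write $\bar x:=(-x_1,x_2)$. Let $b^N_+$ be the sum of the fields \eqref{eq:field} over all cells of generations $1,\dots,N$, and set
\[
b^N(t,x):=b^N_+(t,x)+\overline{b^N_+(t,\bar x)} .
\]
This is a smooth divergence-free field on $[0,T]\times\T^2$, where we identify $\T^2$ with $[-\frac12,\frac12)^2$. Generation $k$ contributes at most
\[
C\,n^k\,\tau_k\,\Big(\frac{\ell_k}{\tau_k}\Big)^2\ell_k^{4/p}=C'\Big(\frac{nK^{-2-4/p}}{\lambda}\Big)^k
\]
to its squared $L^2_tL^p_x$-norm. By \eqref{eq:parameters}, $b^N$ converges in $L^2_tL^p_x$ to a divergence-free field $b$.

\begin{lemma}\label{lem:transport}
Let $N\ge1$, let $I\times S$ be a cell of generation $N$, and let $s\in I$. Let $X$ solve \eqref{intro:SDE} with drift $b^N$, started at time $s$ from the center of $S$. Then, with probability at least $\frac34$, we have $X_t\in(S^{(0)})^*$ for all $t\in[2n\tau_1,\tau_0]$.
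\end{lemma}

\begin{proof}
For $0\le k\le N$, let $I^{(k)}\times S^{(k)}$ be the ancestor of $I\times S$ in generation $k$, with $I^{(N)}\times S^{(N)}=I\times S$. Let $t_k$ be the right endpoint of $I^{(k)}$. For $k\ge1$, let $J^{(k)}=[t_k,t_k+\tau_k)$ and $D^{(k)}$ be the sliding interval and the destination of this ancestor. Define a path $y$ on $[s,\tau_0]$ as follows. It starts from the center of $S$, moves with the velocity of the sliding square during $J^{(N)},\dots,J^{(1)}$, and rests at all other times.

By backward induction, $y(t_k)\in(S^{(k)})^*$ for all $k$. Indeed, this is true for $k=N$. If it holds for some $k\ge1$, then $y$ stays in the middle third of the sliding square during $J^{(k)}$. Afterwards it rests in $(D^{(k)})^*\subseteq(S^{(k-1)})^*$ until time $t_{k-1}$.

We claim that, for $1\le k\le N$,
\begin{equation}\label{eq:rigid}
b^N(t,x)=\dot y(t)\qquad\text{whenever }t_k\le t\le t_{k-1}\text{ and }|x-y(t)|\le\ell_k/6 .
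\end{equation}
For $t\in J^{(k)}$, this follows from $U=(1,0)$ on $[-\frac13,\frac13]^2$. For the remaining $t$, we have $x\in D^{(k)}$ and $\dot y(t)=0$. At such times, $b^N_+$ is supported in the squares and the sliding squares of the later siblings of $I^{(k)}\times S^{(k)}$. The former lie in the leftmost column of the grid. The latter move in a different row than that of $D^{(k)}$, or stop to the left of $D^{(k)}$, by the ordering of the destinations. So none of them meets $D^{(k)}$, and \eqref{eq:rigid} follows. In addition, $b^N$ vanishes identically during $I$.

By Doob's inequality and \eqref{eq:tau0}, the event
\[
\Omega_s:=\Big\{\sqrt2\sup_{s\le t\le s+\tau_{k-1}}|W_t-W_s|\le\ell_k/6\ \text{ for all }k\ge1\Big\}
\]
has probability at least $\frac34$. Since $t_{k-1}-s\le\tau_{k-1}$, \eqref{eq:rigid} shows that on $\Omega_s$ the path $y(t)+\sqrt2(W_t-W_s)$ solves the integral equation for $X$ on $[s,\tau_0]$. As $b^N$ is smooth, this path equals $X$. For $t\in[2n\tau_1,\tau_0]$, it lies in $D^{(1)}\subseteq(S^{(0)})^*$.
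\end{proof}

\subsection{Non-uniqueness}
We use Nash's estimate in the following standard form. If the drift in \eqref{intro:SDE} is smooth and divergence-free on $[0,T]\times\T^2$, then the transition density satisfies $\Gamma(s,x;t,y)\le C_T(t-s)^{-1}$, with $C_T$ independent of the drift. (The argument of \cite{Nas58} applies, because such a drift drops out of the $L^2$-energy identity for both the equation and its adjoint.) Since $\Gamma(s,x;t,\cdot)$ is a probability density, it follows that
\begin{equation}\label{eq:Nash}
\|\Gamma(s,x;t,\cdot)\|_{L^q(\T^2)}\le C\,(t-s)^{-1/q'} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:AD} \textup{(b)}]
Let $\pi_N$ be the uniform probability measure on the union of the time intervals of the cells of generation $N$. If $s$ belongs to such an interval, let $x_N(s)$ be the center of the corresponding square. With $\Gamma_N$ the transition density for the drift $b^N$, define
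\[
w_N(t,x):=\int_{[0,t)}\Gamma_N\big(s,x_N(s);t,x\big)\,\pi_N(ds),\qquad u_N(t,x):=w_N(t,x)-w_N(t,\bar x).
\]

\smallskip\noindent\textbf{Step 1} (Uniform bound).
Every interval of length $\tau_k$ has $\pi_N$-measure at most $2n^{-k}$. For $k\le N$, it overlaps at most two time intervals of generation $k$, and each of these has measure $n^{-k}$. For $k>N$, its measure is at most $n^{-N}\lambda^{k-N}\le n^{-k}$. We split the integral defining $w_N$ according to $t-s>\tau_0$ or $\tau_{k+1}<t-s\le\tau_k$. By \eqref{eq:Nash},
\[
\|w_N(t)\|_{L^q}\le C\Big(\tau_0^{-1/q'}+\sum_{k\ge0}2n^{-k}\,\tau_{k+1}^{-1/q'}\Big).
\]
The series converges by the third condition in \eqref{eq:parameters}. Hence, along a subsequence, $u_N$ converges weakly-$*$ in $L^\infty_tL^q_x$ to some $u$.

\smallskip\noindent\textbf{Step 2} ($u$ is a solution with initial datum $0$).
Let $\phi\in C_c^\infty([0,T)\times\T^2)$. By It\^o's formula and the reflection symmetry of $b^N$,
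\[
\int_Qu_N\,(\partial_t\phi+L_{b^N}\phi)=-\int\Big(\phi\big(s,x_N(s)\big)-\phi\big(s,\overline{x_N(s)}\big)\Big)\,\pi_N(ds).
\]
The right-hand side is bounded in modulus by $\ell_N\|\nabla\phi\|_\infty$ and thus tends to $0$. Since $p\ge q'$, we have $b^N\to b$ in $L^1_tL^{q'}_x$, so we can pass to the limit on the left. This gives \eqref{eq:AD-weak} with $u_0=0$.

\smallskip\noindent\textbf{Step 3} ($u\ne0$).
Choose $\varphi\in C^\infty(\T^2)$ with $\varphi(\bar x)=-\varphi(x)$, $|\varphi|\le1$, and $\varphi=1$ on $(S^{(0)})^*=[\frac16,\frac13]^2$. The measure $\pi_N$ is concentrated on $[0,2n\tau_1)$. By Lemma \ref{lem:transport}, for all $t\in[2n\tau_1,\tau_0]$,
\[
\int\varphi\,u_N(t)\,dx=2\int\varphi\,w_N(t)\,dx\ge2\Big(\frac34-\frac14\Big)=1 .
\]
This interval has positive length and does not depend on $N$. Integrating over it and letting $N\to\infty$ shows $u\ne0$.
\end{proof}

\begin{remark}
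The example also shows that the power $2$ in the definition of finite energy is optimal for \eqref{eq:contraction}. Given $1\le r<2$, apply Theorem \ref{thm:AD} (b) with $q=2$ and $p=2r$. This yields a nonzero solution with initial datum $0$ and $\int_Q|b|^r|u|<\infty$.
\end{remark}

\end{document}
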